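\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\Mod}{{\mathrm{Mod}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\End}{{\mathrm{End}}}
\newcommand{\Ext}{{\mathrm{Ext}}}
\newcommand{\cI}{{\mathcal I}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}

\title[Representations of mapping class groups]{Representations of mapping class groups below exponential dimension}
\author{Claude}
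\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a representation of the mapping class group of a compact oriented surface of genus $g\geq 3$ over an arbitrary field. We show that if $\dim V<2^{g-2}$, then the Torelli group acts unipotently on $V$. Over $\CC$, the composition factors of $V$ are then algebraic representations of the symplectic group. In particular, the dimension of a faithful representation must be at least exponential in $g$. As an application, for $g\geq 9$ and at most one boundary component or puncture, we classify the complex representations of dimension less than $2g^2-g-1$.
\end{abstract}
\maketitle

\section{Introduction}

The Torelli group is the part of the mapping class group that is invisible to homology. More precisely, let $\Sigma$ be a compact connected oriented surface of genus $g$, let $\widehat\Sigma$ be the closed surface obtained by capping its boundary components with discs, and set $H=H_1(\widehat\Sigma;\ZZ)$. The action of the mapping class group on $H$ gives an exact sequence
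\[
1\longrightarrow \cI(\Sigma)\longrightarrow \Mod(\Sigma)\longrightarrow \Sp_{2g}(\ZZ)\longrightarrow 1,
\]
and we call $\cI(\Sigma)$ the Torelli group.

The known linear representations of $\Mod(\Sigma)$ are of two kinds. Those of the first kind are iterated extensions of algebraic representations of $\Sp_{2g}$, and they include families whose dimensions are polynomial in $g$. The others, such as the representations coming from finite quotients, finite covers or topological quantum field theory, have dimensions that grow at least exponentially. Our subject is the problem of whether there are further representations of small dimension.

This problem has been studied by several authors over $\CC$. Following a result of Funar \cite{Fu11}, Franks and Handel \cite{FH13} and Korkmaz \cite{Ko23} proved that for $g\geq 3$ the representations of dimension less than $2g$ are trivial. Korkmaz also showed that $H_\CC=H\otimes\CC$ is the only nontrivial one of dimension $2g$, and that none of dimension at most $3g-3$ is faithful. Kasahara \cite{Ka24} treated dimension $2g+1$ for $g\geq 7$. Kaufmann, Salter, Zhang and Zhong \cite{KSZZ} carried the classification up to dimension $4g-4$ for surfaces with at most one boundary component or puncture, and Brevidelli \cite{Br26} obtained the lower bound $4g-3$ for faithful representations (in both cases excluding a few small genera). To my knowledge, no classification and no lower bound for faithful representations was known beyond a range linear in $g$.

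The main result of the paper solves the problem in an exponential range.

\begin{mainthm}\label{thm:A}
Let $\Sigma$ have genus $g\geq 3$ and any number of boundary components. Let $V$ be a representation of $\Mod(\Sigma)$ over a field $\KK$ such that
\begin{equation}\label{eq:bound}
\dim V<4^{\lfloor (g-1)/2\rfloor}.
\end{equation}
(This holds whenever $\dim V<2^{g-2}$.) Then:
\begin{itemize}[wide]
\item[(a)] The group $\cI(\Sigma)$ acts trivially on every composition factor of $V$, and every Dehn twist acts unipotently on $V$. {\em (See Proposition \ref{prop:dimension}, Theorem \ref{thm:degree} and Corollary \ref{cor:twists}.)}
\item[(b)] If $\KK=\CC$, every composition factor of $V$ comes from an irreducible algebraic representation of $\Sp_{2g}(\CC)$. Consequently, $V$ is a representation of the completion of $\Mod(\Sigma)$ relative to $\Sp_{2g}$. {\em (See Corollary \ref{cor:factors}.)}
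\item[(c)] If $\KK$ has characteristic $p>0$, the action on every composition factor of $V$ factors through $\Sp_{2g}(\FF_p)$. {\em (See Corollary \ref{cor:factors}.)}
\item[(d)] The representation $V$ is not faithful. {\em (See \S\ref{sec:end}.)}
\end{itemize}
\end{mainthm}

The theorem also applies to pure mapping class groups of punctured surfaces, since these are quotients of the groups above. The relative completion in (b) is the proalgebraic group studied by Hain \cite{Ha97}.

An exponential bound is the most one can ask for in (a) and (b). Part (b) fails for a Weil representation of $\Sp_{2g}(\FF_3)$ of dimension $(3^g-1)/2$. If $\Sigma$ has one boundary component, part (a) fails for the first homology of its mod 2 homology cover, which has dimension $1+4^g(2g-1)$ and on which a bounding pair map has eigenvalue $-1$ (compare \cite{Lo97}). We do not determine the optimal base of the exponential, nor whether $\Mod(\Sigma)$ is linear.

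The hypothesis \eqref{eq:bound} is used only once, to show that
\begin{equation}\label{eq:product}
(T_{c_1}-1)\cdots(T_{c_{g-1}}-1)V=0
\end{equation}
for disjoint curves $c_1,\dots,c_{g-1}$ with connected complement. Condition \eqref{eq:product} by itself implies all the conclusions. It allows us to construct a nonzero equivariant function $v(c_1,\dots,c_m)\in V$ of $m$ disjoint curves that obeys the Picard--Lefschetz formula in each variable. We choose such a function with $m$ as small as possible. Any failure of $v$ to be invariant under the Torelli group then produces a function of the same kind in $m-1$ or $m-3$ variables, which must vanish.

Conditions like \eqref{eq:product} are modelled on the polynomial functors of Eilenberg and Mac Lane \cite{EM54} and the coefficient systems of finite degree used in homological stability \cite{Iv93}, although here there is only one group and no functor. Restricting subspaces defined by Dehn twists to the mapping class group of a complementary subsurface is the basic device of \cite{FH13} and \cite{Ko23}. The main external inputs for part (a) are the generating sets for the Torelli group due to Johnson \cite{Jo83} and to Church and Putman \cite{CP15}.

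\medskip
\noindent{\bf Application to the classification in the quadratic range.}
After $\CC$ and $H_\CC$, the smallest irreducible algebraic representation of $\Sp_{2g}$ is the primitive part of $\bigwedge^2H_\CC$, of dimension $2g^2-g-1$. Theorem \ref{thm:A} extends the classification of \cite{KSZZ} up to this dimension. For $\Sigma$ with one boundary component, let $\widetilde H$ be the first complex homology of the unit tangent bundle of $\Sigma$. It has dimension $2g+1$.

\begin{mainthm}\label{thm:B}
Let $\Sigma$ have genus $g\geq 9$ and one boundary component. Every complex representation of $\Mod(\Sigma)$ of dimension less than $2g^2-g-1$ is a direct sum of copies of $\CC$, $H_\CC$, $\widetilde H$ and the dual $\widetilde H^\vee$. The same holds for a once-punctured surface. For a closed surface it holds with only $\CC$ and $H_\CC$.
\end{mainthm}

The bound on the dimension is sharp, because of the representation just mentioned.

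\medskip
\noindent{\bf Conventions and notation.}
Unless stated otherwise, surfaces are compact, connected and oriented, and $\Sigma_h^1$ is a surface of genus $h$ with one boundary component. A handle is a subsurface homeomorphic to $\Sigma_1^1$. Mapping classes fix the boundary pointwise. Curves are simple and closed, and are taken up to isotopy when convenient. Intersections are transverse.

We write $T_x$ for the Dehn twist about $x$, and $X_x$ for the operator $T_x-1$. The sign of the intersection form on $H$ is chosen so that $X_x\eta=\langle x,\eta\rangle[x]$. If $R$ is a subsurface of $\Sigma$ or is obtained by cutting $\Sigma$, then $\Mod(R)$ acts through its natural map to $\Mod(\Sigma)$. Representations are finite-dimensional. We use the change of coordinates principle \cite[\S 1.3]{FM12} without comment.

\section{The setup and topological preliminaries}

\subsection{}
We shall use two standard facts about a surface $R$ (see \cite[Corollary 4.16 and \S 5.1]{FM12}).
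\begin{itemize}
\item[(M1)] If $R$ has genus at least $2$, then $\Mod(R)$ is generated by the twists about a finite set of nonseparating curves, any two of which meet at most once, and whose union is connected. For $R=\Sigma_h^1$ one can take the Humphries curves: a chain $\gamma_1,\dots,\gamma_{2h}$, and a boundary component $\beta$ of a neighbourhood of $\gamma_1\cup\gamma_2\cup\gamma_3$.
\item[(M2)] If $R$ has genus at least $3$, then $\Mod(R)$ is perfect.
\end{itemize}

\begin{lemma}\label{lem:trivial}
Let $R$ have genus at least $3$, and let $a,b$ be curves in $R$ that meet once. A representation of $\Mod(R)$ in which $T_a=T_b$ is trivial.
\end{lemma}

\begin{proof}
By conjugation, the same equality holds for any two curves that meet once. The image is therefore cyclic by (M1), and trivial by (M2).
\end{proof}

\subsection{}
The next lemma is a form of a well known generation statement. A band is a 1-handle attached to the boundary so that the result is oriented.

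\begin{lemma}\label{lem:band}
Let $R$ have genus at least $2$, and let $R^+$ be obtained by attaching a band to $R$. Let $x$ be a curve that runs once along the band and meets $R$ in an arc $\alpha$ that does not separate $R$. Then $\Mod(R^+)$ is generated by $\Mod(R)$ and $T_x$.
\end{lemma}

\begin{proof}
Let $G$ be the subgroup they generate. Suppose first that both ends of the band lie on one boundary component of $R$. Let $\partial$ be one of the two boundary components of $R^+$ that run along the band. Capping $\partial$ gives back $R$. By the Birman exact sequence \cite[\S 4.2]{FM12}, the group $\Mod(R^+)$ is therefore generated by $\Mod(R)$, the twist $T_\partial$, and the maps that push $\partial$ along loops.

The curves $x$ and $\partial$ bound a pair of pants together with a curve $x_0\subset R$, and $T_xT_{x_0}^{-1}\in G$ pushes $\partial$ along the loop defined by $\alpha$. The group $\Mod(R)$ is transitive on the nonseparating arcs with the same endpoints as $\alpha$, and the corresponding loops generate the fundamental group. Hence $\Mod(R^+)=G\langle T_\partial\rangle$. Since $T_\partial$ is central, $G$ is normal. It contains a nonseparating twist, so it is the whole group by (M1).

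Now suppose that the ends of the band lie on different boundary components. If $R$ has genus $h$ and no other boundary components, we may identify $R^+$ with $\Sigma_{h+1}^1$ so that $R$ is a neighbourhood of $\gamma_1\cup\dots\cup\gamma_{2h+1}$ and $x=\gamma_{2h+2}$. Then $G$ contains the Humphries generators. In general, cut $R$ along arcs, disjoint from $\alpha$ and the band, that join each additional boundary component to one of the first two. Apply the case just treated to the cut surface. Then undo the cuts one at a time, applying the first case with curves contained in $R$.
\end{proof}

\subsection{}
Let $Y\subset\Sigma$ be a subsurface with exactly two boundary components $d,d'$. The bounding pair map of $Y$ is $t=T_dT_{d'}^{-1}\in\cI(\Sigma)$, where we perform both twists inside $Y$. We say that a curve {\it crosses} $Y$ if it meets each of $d$ and $d'$ exactly once.

\begin{lemma}\label{lem:parallel}
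Let $x$ cross $Y$, let $\alpha=x\cap Y$, and let $\epsilon=\pm1$. For one of the two parallel copies $\alpha'$ of $\alpha$, the arc $t^\epsilon(\alpha')$ can be made disjoint from $\alpha$ by an isotopy in $Y$ that fixes its endpoints. In particular, $t(x)$ is isotopic to a curve disjoint from $x$.
\end{lemma}

\begin{proof}
Orient $\alpha$ from $d$ to $d'$. The map $t^\epsilon$ makes such an arc turn in one direction near $d$, say right, and in the other direction near $d'$. Take $\alpha'$ just to the right of $\alpha$. Its image goes around $d$, meeting $\alpha$ only at the end of this circuit. It then runs alongside $\alpha$, turns left across $\alpha$, and goes around $d'$. The two intersection points are the vertices of a bigon.
\end{proof}

\subsection{}\label{sec:generators}
Present $\Sigma_h^1$ as the double cover of a disc branched at the consecutive vertices $p_1,\dots,p_{2h+1}$ of a convex polygon. Let $\gamma_j$ be the preimage of the edge $p_jp_{j+1}$, and let $\beta$ be as in (M1). For $I\subset\{1,\dots,2h+1\}$ of even cardinality at least $4$, let $Y_I$ be the preimage of a small disc neighbourhood of the convex hull of $\{p_i:i\in I\}$. It has two boundary components. Let $t_I$ be its bounding pair map.

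We note that $\gamma_j$ crosses $Y_I$ if exactly one of $j,j+1$ belongs to $I$, and is disjoint from $\partial Y_I$ otherwise. Also, $\beta$ is disjoint from $\gamma_1,\gamma_3,\gamma_5$.

\begin{thm}[Johnson \cite{Jo83}]\label{thm:johnson}
For $h\geq3$, the group $\cI(\Sigma_h^1)$ is generated by the conjugates of the $t_I$ by powers of $T_\beta$.
\end{thm}

In Johnson's terminology, the $t_I$ are the straight chain maps. His remaining generators, the $\beta$-chain maps, are conjugates of some of these by the twist about $\beta$.

The second result that we need builds on work of Putman \cite{Pu12}.

\begin{thm}[Church and Putman {\cite[Proposition 4.5]{CP15}}]\label{thm:CP}
Let $g\geq3$. There are disjoint handles $A_1,\dots,A_g\subset\Sigma_g^1$ and subsurfaces $S_J\cong\Sigma_3^1$, indexed by the 3-element subsets $J$ of $\{1,\dots,g\}$, with the following properties. The surface $S_J$ contains $A_j$ for $j\in J$ and is disjoint from the other $A_j$, and the groups $\cI(S_J)$ generate $\cI(\Sigma_g^1)$.
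\end{thm}

\section{The degree of a representation}

\subsection{}
An {\it $m$-system} is an ordered tuple $c=(c_1,\dots,c_m)$ of disjoint oriented curves in $\Sigma$ with connected complement. For disjoint curves, the last condition is equivalent to linear independence in $H$. The group $\Mod(\Sigma)$ is transitive on $m$-systems. The surface $\Sigma_c$ obtained by cutting along $c$ has genus $g-m$, and the stabilizer of $c$ is the image of $\Mod(\Sigma_c)$. A curve is {\it dual} to $c_i$ if it meets $c_i$ once and is disjoint from the other $c_j$.

We say that a representation $V$ of $\Mod(\Sigma)$ has {\it degree at most $m$}, where $0\leq m<g$, if
\[
X_{c_1}\cdots X_{c_{m+1}}V=0
\]
for one (hence every) $(m+1)$-system. The property passes to subquotients. Condition \eqref{eq:product} says that the degree is at most $g-2$.

\subsection{}
We first show that a representation of small dimension has small degree. We need a lemma on the braid group $B_6$. Over $\CC$ it follows from Formanek's results \cite{Fo96}, and we include a proof for all characteristics.

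\begin{lemma}\label{lem:braid}
Over an algebraically closed field, $B_6$ has no irreducible representation of dimension $2$ or $3$.
\end{lemma}

\begin{proof}
Suppose that there is one, and let $\sigma_1,\dots,\sigma_5$ be the images of the standard generators. No two adjacent $\sigma_i$ commute, since otherwise all would be equal. Thus $\sigma_1$ is not scalar. Its centralizer contains $\sigma_3$ and $\sigma_4$, so it is not commutative, and $\sigma_1$ has no cyclic vector. It follows that the dimension is $3$ and that $\sigma_1-\lambda$ has rank one for some $\lambda\neq0$.

Write $\sigma_i=\lambda(1+u_i\otimes\ell_i)$, with $u_i$ a vector and $\ell_i$ a linear form. The scalar $s=\ell_i(u_i)$ is independent of $i$, and $1+s\neq0$. For adjacent $i,j$ the braid relation reads
\[
\bigl(1+s+\ell_i(u_j)\ell_j(u_i)\bigr)(\sigma_i-\sigma_j)=0,
\]
so that $\ell_i(u_j)\neq0$. Now let $|i-j|\geq2$. If $\ell_i(u_j)\neq0$, then commutativity forces $u_i\otimes\ell_i$ and $u_j\otimes\ell_j$ to be proportional. This is impossible, since some $\sigma_k$ commutes with exactly one of $\sigma_i,\sigma_j$.

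The $5\times5$ matrix $(\ell_i(u_j))$ is therefore tridiagonal, with nonzero entries next to the diagonal. Its rank is at least $4$, a contradiction.
\end{proof}

\begin{prop}\label{prop:dimension}
Let $g\geq3$ and $r=\lfloor(g-1)/2\rfloor$. If $\dim V<4^r$, then $V$ has degree at most $r-1$.
\end{prop}

\begin{proof}
We may assume that $\KK$ is algebraically closed. Choose disjoint subsurfaces $S_1,\dots,S_r$ homeomorphic to $\Sigma_2^1$, and set $G_i=\Mod(S_i)$. The five Humphries curves in genus $2$ form a chain, so $G_i$ is a quotient of $B_6$. Its commutator subgroup $G_i'$ is therefore perfect \cite{GL69}. Consequently, the ideal $J_i$ of $\KK[G_i]$ generated by the elements $f-1$ with $f\in G_i'$ satisfies $J_i^2=J_i$.

A composition factor of $V$ for $G_1\times\dots\times G_r$ is a tensor product of irreducible representations $W_i$ of the $G_i$. Some $W_i$ has dimension less than $4$. By Lemma \ref{lem:braid} it has dimension $1$, and so it is killed by $J_i$. The ideal $J_1\otimes\dots\otimes J_r$ thus acts nilpotently on $V$. Being idempotent, it acts as zero.

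Choose curves $a_i,b_i\subset S_i$ that meet once. Their twists are conjugate in $G_i$, so $D_i=T_{a_i}-T_{b_i}$ belongs to $J_i$. Hence
\begin{equation}\label{eq:replace}
X_{a_1}\cdots X_{a_i}D_{i+1}\cdots D_rV=0
\end{equation}
for $i=0$. Suppose that \eqref{eq:replace} holds for $i-1$. The subspace $X_{a_1}\cdots X_{a_{i-1}}D_{i+1}\cdots D_rV$ is then killed by $D_i$. It is stable under the mapping class group of the complement of $\bigcup_{j\neq i}S_j$, which has genus $g-2(r-1)\geq3$. By Lemma \ref{lem:trivial} it is killed by $X_{a_i}$. By induction, \eqref{eq:replace} holds for $i=r$.
\end{proof}

\subsection{}\label{sec:PL}
Let $c$ be an $m$-system. We call $v\in V$ a {\it Picard--Lefschetz vector} for $c$ if it is fixed by $\Mod(\Sigma_c)$ and if, for each $i$,
\begin{equation}\label{eq:PL}
X_{c_i}X_bv=-v
\end{equation}
for a curve $b$ dual to $c_i$. As $\Mod(\Sigma_c)$ is transitive on these dual curves, \eqref{eq:PL} then holds for all of them. We call $m$ the {\it length}. In length $0$ the definition says that $v$ is fixed by $\Mod(\Sigma)$. The model example is $[c_1]\otimes\dots\otimes[c_m]\in H^{\otimes m}$.

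Such a vector defines an equivariant function on $m$-systems, by $v(fc)=fv$. Each value is a Picard--Lefschetz vector for the corresponding system. We state the properties of this function in the first one or two variables; they hold equally in the others.

\begin{lemma}\label{lem:rule}
Let $(c_1,\dots,c_m)$ and $(b,c_2,\dots,c_m)$ be systems such that $b$ meets $c_1$ at most once. Then
\[
X_b\,v(c_1,c_2,\dots,c_m)=\langle b,c_1\rangle\,v(b,c_2,\dots,c_m).
\]
\end{lemma}

\begin{proof}
Write $v=v(c_1,\dots,c_m)$. If $b$ and $c_1$ are disjoint, both sides vanish. Otherwise set $w=T_{c_1}T_bT_{c_1}$. This mapping class exchanges the unoriented curves $c_1$ and $b$, and fixes $c_2,\dots,c_m$. It sends $c_1$ to $b$ with its orientation multiplied by $\langle b,c_1\rangle$, and $w^2$ reverses $c_1$.

From $X_{c_1}v=0$ and \eqref{eq:PL} we obtain $wv=X_bv$. Hence $w^2v=wX_bv=X_{c_1}wv=-v$. Thus reversing a curve changes the sign of the function $v$, and the identity $X_bv=wv$ is the desired formula.
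\end{proof}

\begin{prop}\label{prop:existence}
If $V\neq0$ has degree at most $g-2$, then it contains a nonzero Picard--Lefschetz vector of length at most $g-2$.
\end{prop}

\begin{proof}
Choose an $m$-system $c$ with $m$ maximal such that $P=X_{c_1}\cdots X_{c_m}$ is nonzero on $V$. Then $m\leq g-2$. By maximality, $PV$ is fixed by every twist about a nonseparating curve of $\Sigma_c$. By (M1) it is fixed by $\Mod(\Sigma_c)$. In particular, $X_{c_i}P=0$ for all $i$.

Choose disjoint handles $A_i\supset c_i$ and dual curves $b_i\subset A_i$. Set $X_i=X_{c_i}$ and $Y_i=X_{b_i}$. Operators with different indices commute. Let $F_i$ be the complement of $\bigcup_{j\neq i}A_j$; it has genus $g-m+1\geq3$. The subspace $U_i=(\prod_{j\neq i}X_j)V$ is stable under $\Mod(F_i)$. On it we have $X_i^2=0$, and by conjugation $Y_i^2=0$. The braid relation now gives
\begin{equation}\label{eq:braid}
X_i+X_iY_iX_i=Y_i+Y_iX_iY_i\qquad\text{on }U_i.
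\end{equation}
Multiplying on the right by $Y_i$, we get $(X_iY_i)^2=-X_iY_i$ on $U_i$. It follows that every vector in the image of $\prod_iX_iY_i$, which is contained in $PV$, is a Picard--Lefschetz vector for $c$.

It remains to see that this image is nonzero. We show by induction that
\[
Q_i=\prod_{j\leq i}X_jY_j\prod_{j>i}X_j\neq0,
\]
starting from $Q_0=P$. Let $W\subset U_i$ be the image of $\prod_{j<i}X_jY_j\prod_{j>i}X_j$. It is stable under $\Mod(F_i)$. If $Q_i=0$, then $X_iY_i=0$ on $W$, so $X_i=Y_i$ on $W$ by \eqref{eq:braid}. Lemma \ref{lem:trivial} gives $X_iW=0$, that is, $Q_{i-1}=0$.
\end{proof}

\section{The action of the Torelli group}

Our goal in this section is Theorem \ref{thm:degree}. From here to the end of \S\ref{sec:three}, we fix a nonzero representation $V$ of degree at most $g-2$, and a nonzero Picard--Lefschetz vector $v\in V$ of the smallest possible length $m$, for a system $c$. By Proposition \ref{prop:existence},
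\[
g-m\geq2.
\]
We will show that $\cI(\Sigma)$ fixes $v$. The results below apply also to every translate $fv$, with the system $fc$.

\subsection{}
We begin by varying one curve.

\begin{prop}\label{prop:linear}
Let $m\geq1$, and let $\Lambda\subset H$ be the orthogonal complement of $[c_2],\dots,[c_m]$. There is a unique additive map $L:\Lambda\to V$ such that
\[
v(x,c_2,\dots,c_m)=L([x])
\]
for every system $(x,c_2,\dots,c_m)$.
\end{prop}

\begin{proof}
Let $F$ be obtained by cutting $\Sigma$ along $c_2,\dots,c_m$. It has genus at least $3$. For an oriented nonseparating curve $x$ of $F$, set
\[
\tilde x=\bigl(v(x,c_2,\dots,c_m),[x]\bigr)\in V\oplus H.
\]
Let $\mathcal D$ be a set of curves of $F$ as in (M1), and let $Z$ be the additive group generated by the $\tilde d$ with $d\in\mathcal D$. By Lemma \ref{lem:rule},
\begin{equation}\label{eq:Z}
X_d(z,\eta)=\langle d,\eta\rangle\,\tilde d\qquad\text{for all }(z,\eta)\in Z
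\end{equation}
and all $d\in\mathcal D$. Thus $Z$ is stable under the $T_d^{\pm1}$, and hence under $\Mod(F)$. It follows that $Z$ contains every $\tilde x$, and that \eqref{eq:Z} holds for every nonseparating curve $d$ of $F$. The classes $[x]$ generate $\Lambda$. It is therefore enough to show that $(z,0)\in Z$ implies $z=0$.

By \eqref{eq:Z}, such a vector $z$ is fixed by $\Mod(F)$. We claim that it is a Picard--Lefschetz vector for $(c_2,\dots,c_m)$, so that it vanishes by the minimality of $m$.

Fix $j\geq2$ and a curve $b$ dual to $c_j$. In $F$ it is an arc joining two different boundary components. Cutting along this arc gives a surface $F'$ of the same genus, from which $F$ is obtained by attaching a band. Let $Z'\subset Z$ be generated by the $\tilde y$ with $y$ nonseparating in $F'$, and let $x$ be a curve as in Lemma \ref{lem:band}. By \eqref{eq:Z} and (M1), the group $Z'+\ZZ\tilde x$ is stable under $\Mod(F')$ and $T_x^{\pm1}$. By Lemma \ref{lem:band} it is stable under $\Mod(F)$, and so it equals $Z$.

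The function $(z',\eta)\mapsto\langle b,\eta\rangle$ vanishes on $Z'$ and takes the value $\pm1$ on $\tilde x$. Hence $(z,0)\in Z'$. Thus $z$ is a linear combination of vectors $v(y,c_2,\dots,c_m)$ with $y$ disjoint from $b$. The operator $X_{c_j}X_b$ acts as $-1$ on each of these, and therefore on $z$. This proves the claim.
\end{proof}

\subsection{}
Next we vary two curves. Let $m\geq2$, and keep $c_3,\dots,c_m$ fixed. For a system $(x,c_3,\dots,c_m)$, let $L_x$ be the additive map given by Proposition \ref{prop:linear}, so that
\[
v(y,x,c_3,\dots,c_m)=L_x([y]).
\]
Its domain depends only on the class $[x]$.

\begin{lemma}\label{lem:two}
If $x$ and $x'$ are two such curves that are disjoint and satisfy $[x]=[x']$, then $L_x=L_{x'}$.
\end{lemma}

\begin{proof}
The complement of $x\cup x'\cup c_3\cup\dots\cup c_m$ has two components, whose genera add up to $g-m+1\geq3$. A class in the domain of $L_x$ is orthogonal to all of these curves, so it is represented by a cycle in their complement.

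Suppose that both components have positive genus. Then the domain of $L_x$ is generated by the classes of curves $y$ that lie in one of the components and do not separate it. For such $y$, both $(y,x,c_3,\dots,c_m)$ and $(y,x',c_3,\dots,c_m)$ are systems. By Proposition \ref{prop:linear} in the second variable, $v$ takes the same value on them. Hence $L_x=L_{x'}$.

If one component has genus $0$, choose a curve $x''$ in the other component that separates $x$ from $x'$, leaves positive genus on both sides, and does not separate the two copies of any $c_l$ with $l\geq3$. Orient it so that $[x'']=[x]$. The previous case applies to both pairs $(x,x'')$ and $(x'',x')$.
\end{proof}

\begin{cor}\label{cor:BP}
Let $t$ be the bounding pair map of $Y$. Suppose that at most two curves of $c$ cross $Y$, and that the others are disjoint from $\partial Y$. Then $tv=v$.
\end{cor}

\begin{proof}
We have $tv=v(tc)$, and $t$ acts trivially on $H$. If at most one curve crosses $Y$, apply Proposition \ref{prop:linear}. If $c_1$ and $c_2$ cross $Y$, then $tc_2$ can be made disjoint from $c_2$ by Lemma \ref{lem:parallel}. Lemma \ref{lem:two} then gives
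\[
v(tc)=L_{tc_2}([tc_1])=L_{c_2}([c_1])=v.\qedhere
\]
\end{proof}

\subsection{}
Call a subsurface $S\subset\Sigma$ {\it admissible} if it has genus at least $3$, each of its boundary components is zero in $H$, and each $c_i$ is either contained in $S$ or disjoint from it. Then $H_1(\widehat S;\ZZ)$ embeds in $H$. Hence $\cI(S)$ consists of the elements of $\Mod(S)$ that act trivially on $H$, and the curves $c_i$ contained in $S$ form a system of $S$. The surface $\Sigma$ itself is admissible if $g\geq3$.

\begin{prop}\label{prop:admissible}
Let $S$ be admissible.
\begin{itemize}[wide]
\item[(a)] Let $S_0\subset S$ have the same genus as $S$ and one boundary component. If $\cI(S_0)$ fixes $v$, then so does $\cI(S)$.
\item[(b)] If $S$ contains at most two curves of $c$, then $\cI(S)$ fixes $v$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $N$ be the kernel of $\Mod(S)\to\Mod(\widehat S)$. Since $\Mod(S_0)$ surjects onto $\Mod(\widehat S)$, we have $\cI(S)=N\cdot\cI(S_0)$. By the Birman exact sequence, $N$ is generated by boundary twists and by maps that push a boundary component along a loop. As the $c_i$ do not separate $S$, it suffices to use loops that meet $\bigcup c_i$ at most once. Each of these generators moves at most one curve of $c$, and acts trivially on $H$. It fixes $v$ by Proposition \ref{prop:linear}.

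(b) Choose $S_0$ as in (a), containing the curves of $c$ that lie in $S$. Identify it with the surface of \S\ref{sec:generators} so that these curves are among $\gamma_1,\gamma_3$. Then $T_\beta$ fixes $c$, and hence $v$. Every $t_I$ fixes $v$ by Corollary \ref{cor:BP}. We conclude by Theorem \ref{thm:johnson} and part (a).
\end{proof}

\subsection{}\label{sec:three}
The case of three curves requires a second use of the minimality of $m$.

\begin{prop}\label{prop:three}
Let $m\geq3$, and let $S\cong\Sigma_3^1$ be a subsurface containing $c_1,c_2,c_3$. Suppose that $c_4,\dots,c_m$ lie in disjoint handles $A_4,\dots,A_m$ outside $S$. Then $\cI(S)$ fixes $v$.
\end{prop}

\begin{proof}
Identify $S$ with the surface of \S\ref{sec:generators} so that $c_1,c_2,c_3$ are $\gamma_1,\gamma_3,\gamma_5$. The twist $T_\beta$ fixes $v$. By Theorem \ref{thm:johnson} and Corollary \ref{cor:BP}, we need only consider a map $t=t_I$ for which all three curves cross $Y=Y_I$. Then $I$ consists of $7$ and one element from each of $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. Set
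\[
z=(t-1)v,
\]
and let $F$ be obtained by cutting $\Sigma$ along $c_4,\dots,c_m$.

It is enough to show that $\Mod(F)$ fixes $z$. Indeed, $t$ commutes with $\Mod(A_l)$, so $z$ satisfies \eqref{eq:PL} for each $c_l$ with $l\geq4$. Thus $z$ will be a Picard--Lefschetz vector of length $m-3$, and hence zero.

Let $Y'$ be the closure of $F\setminus Y$. Each of $c_1,c_2,c_3$ consists of an arc $\alpha_i\subset Y$ and an arc $\alpha_i'\subset Y'$. Cutting $Y$ along the three arcs $\alpha_i$ gives a disc, namely the double cover of a disc branched only at $p_7$. Cutting $S\setminus Y$ along the three arcs $\alpha_i'$ gives an unbranched double cover of an annulus. This cover is connected, because $\partial S$ is connected, so it is a collar of $\partial S$. Therefore the surface $R$ obtained by cutting $Y'$ along the $\alpha_i'$ is connected, of genus $g-m\geq2$. We now enlarge the stabilizer of $z$ in three steps.

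\smallskip
\noindent{\it Step 1: $\Mod(R)$ fixes $z$.} This group commutes with $t$ and fixes $c$.

\smallskip
\noindent{\it Step 2: $\Mod(Y')$ fixes $z$.} For $i=1,2,3$, choose a nonseparating arc of $R$ joining the two copies of a point of $\alpha_i'$. It closes up to a curve $x_i\subset Y'$ dual to $c_i$. Let $c^{(i)}$ be the system obtained from $c$ by replacing $c_i$ with $x_i$. Since $T_{x_i}$ commutes with $t$, Lemma \ref{lem:rule} gives
\[
X_{x_i}z=(t-1)X_{x_i}v=\pm(t-1)\,v(c^{(i)}).
\]
Only two curves of $c^{(i)}$ cross $Y$, and the others miss $\partial Y$. So the right side is zero by Corollary \ref{cor:BP}. By three applications of Lemma \ref{lem:band}, the group $\Mod(R)$ and the $T_{x_i}$ generate $\Mod(Y')$.

\smallskip
\noindent{\it Step 3: $\Mod(F)$ fixes $z$.} Fix $i\in\{1,2,3\}$. The part $R_0$ of $R$ outside $A_4,\dots,A_m$ is connected and has positive genus. Choose $x_i$ as in Step 2, with its arc nonseparating in $R_0$. By Lemma \ref{lem:parallel}, there is a parallel copy of $\alpha_i$ whose image under $t^{-1}$ can be isotoped off $\alpha_i$ inside $Y$. Join its endpoints by an arc in the connected surface $R_0\setminus x_i$. This gives a curve $e_i$ that crosses $Y$ and is disjoint from $x_i$ and from all curves of $c$. In particular, $T_{e_i}v=v$.

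Set $e_i'=t^{-1}(e_i)$. After the isotopy above, both $e_i$ and $e_i'$ are disjoint from $c_i\cup x_i$ and from $A_4,\dots,A_m$. Let $S'$ be the complement in $\Sigma$ of these handles and of a thin neighbourhood of $c_i\cup x_i$, which is also a handle. Then $S'$ is admissible, of genus $g-m+2$. It contains $e_i$, $e_i'$, and exactly two curves of $c$.

As $[e_i']=[e_i]$, the element $T_{e_i'}T_{e_i}^{-1}$ belongs to $\cI(S')$. It fixes $v$ by Proposition \ref{prop:admissible}(b). Hence $T_{e_i'}v=v$, and
\[
T_{e_i}\,tv=t\,T_{e_i'}v=tv.
\]
Thus $T_{e_i}$ fixes $z$.

Finally, attach to $Y'$ three disjoint bands along the arcs $e_i\cap Y$. The result is $F$ with a disc removed. Each arc $e_i\cap Y'$ joins two different boundary components of $Y'$, so it does not separate $Y'$. By three more applications of Lemma \ref{lem:band}, the group $\Mod(Y')$ and the $T_{e_i}$ generate $\Mod(F)$.
\end{proof}

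\subsection{}
We can now prove the main statement, which involves no bound on the dimension.

\begin{thm}\label{thm:degree}
Let $g\geq2$, and let $V$ be a representation of $\Mod(\Sigma)$ of degree at most $g-2$ over any field. Then $\cI(\Sigma)$ acts trivially on every composition factor of $V$.
\end{thm}

\begin{proof}
If $g=2$, the representation is trivial by (M1). Let $g\geq3$. We may assume that $V$ is irreducible. Take $v$ and $c$ as at the beginning of this section. Embed $\Sigma_g^1$ in $\Sigma$ so that each $c_i$ lies in the handle $A_i$ of Theorem \ref{thm:CP}.

Each $S_J$ is admissible and contains at most three curves of $c$. By Propositions \ref{prop:admissible}(b) and \ref{prop:three}, all the groups $\cI(S_J)$ fix $v$. Hence so does $\cI(\Sigma_g^1)$, and then so does $\cI(\Sigma)$ by Proposition \ref{prop:admissible}(a). Since $\cI(\Sigma)$ is a normal subgroup, its fixed vectors form a subrepresentation. This subrepresentation is nonzero, so it is $V$.
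\end{proof}

Over $\CC$ and in genus at least $3$, Dehn twists are known to act quasi-unipotently in every representation (see \cite{Br10}). In our situation one has more.

\begin{cor}\label{cor:twists}
If $g\geq3$ and $V$ has degree at most $g-2$, then every Dehn twist acts unipotently on $V$.
\end{cor}

\begin{proof}
Twists about separating curves belong to $\cI(\Sigma)$, so the theorem applies to them. Let $a$ be nonseparating. The surface $\Sigma_a$ has genus $g-1$, and $X_aV$ is a representation of $\Mod(\Sigma_a)$ of degree at most $g-3$. The twist $T_a$ is the image of a boundary twist of $\Sigma_a$, which belongs to $\cI(\Sigma_a)$. By the theorem, $X_a$ is nilpotent on $X_aV$, and hence on $V$.
\end{proof}

\subsection{}\label{sec:end}
We recall two facts about $\Sp_{2g}(\ZZ)$ for $g\geq2$. First, every complex representation of it agrees with an algebraic representation of $\Sp_{2g}(\CC)$ on a subgroup of finite index. This is superrigidity (\cite[\S 16]{BMS67}, \cite{Ma91}). Second, the $n$-th powers of the transvections $T_a$ generate the principal congruence subgroup of level $n$ \cite{Me65}.

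\begin{cor}\label{cor:factors}
Let $g\geq3$, and let $V$ be irreducible of degree at most $g-2$. If $\KK=\CC$, then $V$ comes from an irreducible algebraic representation of $\Sp_{2g}(\CC)$. If $\KK$ has characteristic $p>0$, then the action factors through $\Sp_{2g}(\FF_p)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:degree} and Corollary \ref{cor:twists}, $V$ is a representation $\rho$ of $\Sp_{2g}(\ZZ)$ in which the $T_a$ act unipotently.

Over $\CC$, let $\rho'$ be the algebraic representation given by superrigidity. The unipotent operators $\rho(T_a)$ and $\rho'(T_a)$ have the same $n$-th power for some $n\geq1$, so they are equal. As the $T_a$ generate, $\rho=\rho'$.

In characteristic $p$, the operator $\rho(T_a)$ has order dividing $p^k$ for some $k\geq1$. So $\rho$ factors through $\Sp_{2g}(\ZZ/p^k)$. The kernel of reduction modulo $p$ is a normal $p$-subgroup of this group, and therefore acts trivially on $V$.
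\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:dimension}, $V$ has degree at most $g-2$. The results above give (a), (c) and the first assertion of (b).

For the second assertion of (b), consider the Zariski closure of the image of $\Mod(\Sigma)$ in $\Sp_{2g}(\CC)\times\GL(V)$. It surjects onto $\Sp_{2g}(\CC)$. The kernel acts trivially on the composition factors of $V$, so it is unipotent. By the universal property of the relative completion, the representation factors through that completion.

For (d), the image of $\cI(\Sigma)$ is nilpotent by (a). But $\cI(\Sigma)$ contains a nonabelian free group, generated by the twists about two separating curves with nonzero geometric intersection number \cite[Theorem 3.14]{FM12}.
\end{proof}

\section{Application to the classification in the quadratic range}

Throughout this section, $\KK=\CC$, $\Sigma=\Sigma_g^1$ with $g\geq9$, and $\Gamma=\Mod(\Sigma)$.

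\subsection{}
We first recall the extensions between $\CC$ and $H_\CC$. The fibre of the unit tangent bundle gives an extension
\[
0\longrightarrow\CC\longrightarrow\widetilde H\longrightarrow H_\CC\longrightarrow0.
\]
Let $t=T_dT_{d'}^{-1}$ be the bounding pair map of a subsurface of genus $h$. Then $t-1$ acts on $\widetilde H$ through the map
\begin{equation}\label{eq:winding}
H_\CC\longrightarrow\CC,\qquad\eta\longmapsto\pm2h\,\langle d,\eta\rangle,
\end{equation}
while the twist about $\partial\Sigma$ acts trivially (see \cite{Tr92}). In particular, the extension does not split.

\begin{lemma}\label{lem:ext}
The groups $\Ext^1_\Gamma(\CC,\CC)$ and $\Ext^1_\Gamma(H_\CC,H_\CC)$ vanish. The groups $\Ext^1_\Gamma(H_\CC,\CC)$ and $\Ext^1_\Gamma(\CC,H_\CC)$ are one-dimensional, spanned by $\widetilde H$ and $\widetilde H^\vee$ respectively.
\end{lemma}

\begin{proof}
This is well known. Let $W$ be an algebraic representation of $\Sp_{2g}$. By superrigidity, an extension of $\CC$ by $W$ over $\Sp_{2g}(\ZZ)$ splits on a subgroup of finite index, and hence splits. Johnson \cite{Jo85} proved that $H_1(\cI(\Sigma);\CC)\cong\bigwedge^3H_\CC$. The inflation-restriction sequence thus gives an injection
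\[
H^1(\Gamma,W)\hookrightarrow\Hom_{\Sp_{2g}}\bigl(\textstyle\bigwedge^3H_\CC,W\bigr).
\]
The target vanishes for $W=\CC$ and $W=\End(H_\CC)$, by considering the action of $-1$. It is one-dimensional for $W=H_\CC\cong H_\CC^\vee$.
\end{proof}

\subsection{}
A representation is uniserial if it has only one composition series. The next lemma says that the two extensions above cannot be blended, in the sense of Grothendieck, in either order.

\begin{lemma}\label{lem:blend}
There is no uniserial representation of $\Gamma$ with successive composition factors $(\CC,H_\CC,\CC)$ or $(H_\CC,\CC,H_\CC)$.
\end{lemma}

\begin{proof}
In such a representation, the two extensions between consecutive factors would be nonzero multiples of the classes in Lemma \ref{lem:ext}.

In the first case, their Yoneda product would vanish in $H^2(\Gamma,\CC)$. Up to a nonzero scalar, this product is the square of a generator of $H^1(\Gamma,H_\CC)$, contracted with the intersection form. By a theorem of Morita (see \cite[\S 5]{Mo89}), the latter is a nonzero multiple of the first Miller--Morita--Mumford class, which is nonzero for $g\geq3$. (This case also follows from \cite{KSZZ}.)

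In the second case, take bounding pair maps $t_1,t_2$ of disjoint subsurfaces of genus $1$, with boundary curves $d_1,d_2$ that are linearly independent in $H$. They act by block unipotent matrices. The corner entry of the commutator of two such matrices depends only on their superdiagonal entries (compare \cite[Theorem A(d)]{Es24}). By \eqref{eq:winding} and its dual, this entry is a nonzero multiple of the endomorphism
\[
\eta\longmapsto\langle d_2,\eta\rangle[d_1]-\langle d_1,\eta\rangle[d_2]
\]
of $H_\CC$. This endomorphism is nonzero. But $t_1$ and $t_2$ commute, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\dim V<2g^2-g-1$. For $g\geq9$ this implies \eqref{eq:bound}. By Theorem \ref{thm:A}(b) and Weyl's dimension formula, every composition factor of $V$ is $\CC$ or $H_\CC$.

Let $E$ be the image of $\CC[\Gamma]$ in $\End(V)$. Extension groups of $E$-modules embed in those of $\Gamma$. By Lemma \ref{lem:ext}, the quiver of $E$ is therefore contained in the oriented cycle with two vertices. Hence $E$ is a Nakayama algebra, and all its indecomposable modules are uniserial \cite[\S V.3]{ASS06}.

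By Lemma \ref{lem:ext}, the factors of a uniserial module alternate between $\CC$ and $H_\CC$. By Lemma \ref{lem:blend}, its length is at most $2$. So it is one of $\CC$, $H_\CC$, $\widetilde H$, $\widetilde H^\vee$.

The mapping class groups of the once-punctured and the closed surface are quotients of $\Gamma$. All four representations descend to the former, since the boundary twist acts trivially on them. A bounding pair map of genus $g-1$ becomes trivial on the closed surface, so by \eqref{eq:winding} neither $\widetilde H$ nor $\widetilde H^\vee$ descends to the latter.
\end{proof}

\end{document}
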